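\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbf R}
\newcommand{\LL}{\mathbf L}
\newcommand{\mf}{\mathfrak}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dev}{dev}

\begin{document}

\title[Lorentz geometries in every dimension]{Lorentz geometries in every dimension: completeness and structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every local isometry of the universal cover of a compact locally homogeneous Lorentz manifold extends to a global isometry. In particular this cover is homogeneous, and every compact manifold modelled on a Lorentz homogeneous space is complete in the sense of $(G,X)$-structures. This was known in dimension $3$, by Dumitrescu and Zeghib, and in higher dimension for special classes of metrics, such as the locally symmetric ones. We also describe the three types of geometries that occur when the local isotropy is not compact.
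\end{abstract}

\maketitle

\section{Introduction, Examples}

A \emph{Lorentz geometry} is a pair $(G,G/I)$, where $G/I$ is a simply connected homogeneous space carrying a $G$-invariant Lorentz metric. A manifold $M$ modelled on it has a developing map $\wt M\to G/I$, and the structure is \emph{complete} when this map is a diffeomorphism. Throughout, $M$ is connected, without boundary, and of dimension $n\geq2$.

The metric that $M$ inherits is \emph{locally homogeneous}: its local Killing fields span every tangent space. In high dimension local homogeneity is a weaker condition than the existence of a model, even for Riemannian metrics \cite{Ko}. The \emph{local isotropy} of such a metric is the group of germs of isometries fixing a point.

If $M$ and its local isotropy are both compact, completeness follows from the Hopf--Rinow theorem. Our purpose is to remove the hypothesis on the isotropy. The following examples show what can be expected.

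\medskip
\emph{Constant curvature.} The models are Minkowski space $\RR^{1,n-1}$, de Sitter space $dS^n$ and anti de Sitter space $AdS^n$, or their universal covers. Their compact forms are complete, by Carri\`ere \cite{Ca} and Klingler \cite{Kl}. A half-space of $\RR^{1,n-1}$ with lightlike boundary is homogeneous, but most of its local isometries do not extend. So extension of local isometries is a stronger property than homogeneity.

\medskip
\emph{Plane waves of Lorentz-SOL type.} Consider the group $\RR\ltimes(\RR^d\times\RR^d)$ with left invariant coframe $dt$, $e^tdx_i$, $e^{-t}dy_i$. It has cocompact lattices, built from $d$ copies of a hyperbolic matrix of $SL(2,\mathbf Z)$. The metric
\[
2e^t\,dt\,dx_1+e^{2t}(dx_2^2+\dots+dx_d^2)+e^{-2t}|dy|^2
\]
therefore descends to compact manifolds. For $d=1$ it is the Lorentz-SOL metric of \cite{DZ}. The $t$-lines are geodesics with affine parameter $e^t$, so they are incomplete.

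\medskip
\emph{Warped products.} On the same group, with $d\geq2$, the metric
\begin{equation}\label{warped}
dt^2+e^{2t}(-dx_1^2+dx_2^2+\dots+dx_d^2)+e^{-2t}|dy|^2
\end{equation}
has isotropy containing $O(1,d-1)$. The $(t,x_1)$-plane is totally geodesic and contains lightlike geodesics with $\dot t=-e^{-t}$, which are again incomplete.

\medskip
Thus a general completeness theorem cannot be deduced from geodesic completeness.

\section{Statement of the results}

\begin{theorem}\label{main}
Let $M$ be a compact locally homogeneous Lorentz manifold of any dimension.

\medskip
Completeness:

(i) Every isometry between connected open subsets of $\wt M$ extends to an isometry of $\wt M$. In particular $M$ is the quotient of a Lorentz homogeneous space by a discrete group acting freely and properly.

(ii) Every local isometry from $\wt M$ to a simply connected homogeneous Lorentz manifold is a diffeomorphism. Hence every structure on a compact manifold modelled on a Lorentz geometry, maximal or not, is complete.

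\medskip
Structure:

(iii) Suppose that the identity component $I$ of the local isotropy is not compact. Up to a finite cover, exactly one of the following holds, where $K$ denotes a compact group.

\begin{itemize}
\item[(a)] $I=K\ltimes U$, with $U$ unipotent. There is a nowhere vanishing lightlike vector field $V$ on $M$, commuting with all local Killing fields. The distribution $V^\perp$ is tangent to a totally geodesic foliation, which lifts to a fibration $\wt M\to\RR$.

\item[(b)] $I=SO_0(1,1)\times K$. There is a transversally Riemannian foliation of $M$, preserved by all local Killing fields. Its leaves are locally isometric to the Minkowski plane, or to a left invariant metric on the $3$-dimensional Heisenberg group with spacelike centre (Lorentz-Heisenberg geometry), or to a left invariant metric on $\wt{SL}(2,\RR)$ preserved by a hyperbolic one-parameter group of right translations.

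\item[(c)] $I=SO_0(1,k)\times K$, with $k\geq2$. Then $\wt M$ is a product $N\times\wt{AdS}{}^{k+1}$ or a warped product $N\times_w\RR^{1,k}$, where $N$ is a homogeneous Riemannian manifold. In the second case $M$ is geodesically complete if and only if $w$ is constant.
\end{itemize}
\end{theorem}

In dimension $3$, completeness is part (iii) of the main theorem of Dumitrescu and Zeghib \cite[Th\'eor\`eme 2.1]{DZ}. They derive it from a classification of the models, whereas our proof needs no list of models. We do not give such a list in higher dimension. Nor do we extend their Bieberbach rigidity, which already fails for some plane waves \cite{HKMZ}.

In higher dimension, geodesic completeness is known for compact manifolds of constant curvature \cite{Ca,Kl}, for compact pp-waves (Leistner and Schliebner \cite{LS}), and for compact Brinkmann manifolds (Mehidi and Zeghib \cite{MZ}). Following work of Leistner and Munn \cite{LM}, Allout and Hanounah \cite{AH} proved it for all compact locally symmetric Lorentz manifolds. Their theorem is a particular case of the following.

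\begin{corollary}
A compact locally homogeneous Lorentz manifold $M$ is geodesically complete as soon as it is locally isometric to some geodesically complete locally homogeneous manifold $M_0$. This applies when $M_0$ is symmetric or, more generally, naturally reductive.
\end{corollary}

Indeed, we may take $M_0$ simply connected. The metrics are analytic, so germs of isometries from $M_0$ or $\wt M$ into $M_0$ extend to everywhere defined local isometries \cite[VI.6]{KN}. Hence $M_0$ is homogeneous, and (ii) applies.

By the Ehresmann--Thurston principle \cite{Go}, the holonomies of $(G,G/I)$-structures on a compact manifold form an open set. So (ii) also gives:

\begin{corollary}
Let $(G,G/I)$ be a Lorentz geometry, and let $\Gamma\subset G$ be a discrete subgroup acting freely, properly and cocompactly on $G/I$. Every homomorphism $\Gamma\to G$ close enough to the inclusion defines a free, proper and cocompact action.
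\end{corollary}

The new cases of Theorem \ref{main} are (a) and (b). In case (a), we first prove completeness along the leaves of $V^\perp$, as is done in \cite{DZ} for $n=3$. For leaves with a flat unimodular lightlike structure, such a result is due to Hanounah and Mehidi \cite{HM}. Our leaves need not be flat, and no invariant transverse metric is assumed. The transverse direction is handled by a cohomological argument that goes back to Goldman and Hirsch \cite{GH}. In case (b), we use the lifetime of lightlike geodesics to construct a flow that contracts a finite volume.

In case (c), the description as a warped product with complete fibres appears in Zeghib \cite[Theorem 1.2]{Ze}; see also Frances \cite[Section 6]{Fr} and, for direct products, \cite{AH}. We do not claim it as new. We give a full proof by the method of Carri\`ere and Klingler, allowing the holonomy to act on flat fibres by homotheties, as it does in example \eqref{warped}.

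\subsubsection*{Organization of the article}
Section \ref{local} determines the possible isotropy groups and reduces (i) and (ii) to the completeness of certain vector fields on a frame bundle. Sections \ref{unip}, \ref{boost} and \ref{simple} prove this completeness, together with (iii), in cases (a), (b) and (c) respectively.

\section{Local Lorentz dynamics}\label{local}

From now on $(M,g)$ is compact and locally homogeneous. The metric is analytic in suitable charts. So a linear isometry between tangent spaces is the differential of a local isometry, necessarily unique as a germ, if and only if it preserves all the tensors $\nabla^jR$ \cite[VI.7]{KN}.

Fix an orthonormal frame $p_0$ at a point $x_0$. The local isotropy is then the stabilizer in $O(1,n-1)$ of a family of tensors. It is an algebraic group, and we write $I$ for its identity component.

\begin{lemma}\label{types}
If $I$ is not compact, then up to conjugacy either $I=SO_0(1,k)\times K$ with $k\geq1$ and $K\subset SO(n-1-k)$, or $I=K\ltimes U$ with $U\neq1$ unipotent and $I$ fixes a lightlike vector. In both cases $K$ is compact.
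\end{lemma}

\begin{proof}
Take a Levi decomposition $\mf i=\mf r\ltimes\mf u$, with $\mf r$ reductive and $\mf u$ the Lie algebra of the unipotent radical $U$. By Mostow's theorem \cite{Mo}, we may assume that $\mf r$ is compatible with the Cartan decomposition $\mf{so}(1,n-1)=\mf{so}(n-1)\oplus\RR^{n-1}$. The subspace $\mf r\cap\RR^{n-1}$, of dimension $k\geq0$, generates $\mf{so}(1,k)$ and is normalized by $\mf r\cap\mf{so}(n-1)$. Hence $\mf r=\mf{so}(1,k)\oplus\mf k$ with $\mf k\subset\mf{so}(n-1-k)$. This settles the case $\mf u=0$.

If $\mf u\neq0$, then $U$ fixes a unique lightlike line $\ell$. This line is preserved by $I$, so $k\leq1$. Suppose that $k=1$. A generator $A$ of $\mf{so}(1,1)$ and a nonzero $E\in\mf u$ span a Borel subalgebra of some $\mf{so}(1,2)\subset\mf{so}(1,n-1)$. A tensor annihilated by $A$ and $E$ is a highest weight vector of weight zero, so it is annihilated by $\mf{so}(1,2)$. Thus $\mf{so}(1,2)\subset\mf i$, which contradicts the invariance of $\ell$. So $k=0$, and $I$ acts trivially on $\ell$.
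\end{proof}

{\bf Constant fields.} The images of $p_0$ under local isometries form a principal subbundle of the frame bundle. Let $P$ be its component through $p_0$. Replacing $M$ by the finite cover $P/I$, we assume that $P\to M$ is a principal $I$-bundle.

Germs of isometries act simply transitively on $P$. Therefore the vector fields on $P$ invariant under these germs form a Lie algebra $\mf g$ that trivializes $TP$. We call them \emph{constant fields}. The vertical ones form the subalgebra $\mf i$. Evaluation at $p_0$ gives an anti-isomorphism from the algebra of germs of Killing fields at $x_0$ onto $\mf g$. The solder form and the Levi-Civita connection form are constant on each element of $\mf g$. They give $I$-equivariant linear maps
\begin{equation}\label{module}
\mf g/\mf i\simeq\RR^{1,n-1},\qquad \mf g\hookrightarrow\RR^{1,n-1}\oplus\mf{so}(1,n-1).
\end{equation}

Let $G$ be the simply connected group with Lie algebra $\mf g$. There is a local diffeomorphism $\delta:\wt P\to G$ carrying constant fields to left invariant fields. It is equivariant for an action of $\pi_1(P)$ on $G$ by left translations.

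We use Palais' theorem \cite{Pa}: a finite-dimensional Lie algebra of vector fields generated by complete fields integrates to an action of the corresponding simply connected group. In particular, the constant fields are all complete if and only if $\delta$ is a covering map, that is, a diffeomorphism.

\begin{proposition}\label{key}
For every choice of $p_0$, the constant fields are complete.
\end{proposition}

This is clear when $I$ is compact, since $P$ is then compact. The other cases occupy the next three sections.

\begin{proof}[Proof of Theorem \ref{main} (i) and (ii), assuming Proposition \ref{key}]
Identify $\wt P$ with $G$, so that the identity lies over $p_0$. The fibres of $\wt P\to\wt M$ are connected, so they are the cosets of the connected subgroup $I'$ with Lie algebra $\mf i$. Thus $I'$ is closed and $\wt M=G/I'$, with the $G$-invariant metric given by \eqref{module}.

Let $f$ be an isometry between connected open subsets of $\wt M$. Make this construction for a frame $p_0$ in its domain, and again for the frame $df(p_0)$. The lift of $f$ identifies the two algebras of constant fields, compatibly with $\mf i$ and \eqref{module}. The resulting isomorphism of groups induces an isometry of $\wt M$ that sends $p_0$ to $df(p_0)$. It extends $f$, which proves (i).

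By (i), the local flow of a Killing field of $\wt M$ near one point extends to a flow of global isometries. So the Killing fields of $\wt M$ are complete. Let $\phi:\wt M\to M_0$ be a local isometry, with $M_0$ homogeneous under a simply connected group $G_0$. The fundamental fields of $G_0$ pull back to complete Killing fields. They define an action of $G_0$ on $\wt M$ for which $\phi$ is equivariant. Its orbits are open, so it is transitive. Hence $\phi$ is a covering, which proves (ii).
\end{proof}

{\bf A compact quotient of $P$.} According to the case in Lemma \ref{types}, put $J=SO_0(1,k)$ or $J=U$. The manifold
\[
Q=P/J
\]
is compact. A $J$-invariant vector field on $P$ projects to a complete field on $Q$, and is therefore complete.

Let $J'\subset G$ be the connected subgroup with Lie algebra $\mf j$. When $J'$ is closed, $\delta$ induces a local diffeomorphism $\dev:\wt Q\to G/J'$. It is equivariant for an action of $\Gamma=\pi_1(Q)$ on $G/J'$ by elements of $G$. The group $J$ acts trivially on $\mf i/\mf j$ and with determinant $1$ on $\mf g/\mf i$. So $G/J'$ has a $G$-invariant volume form.

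The next lemma adapts the theorem of Goldman and Hirsch \cite{GH} on the irreducibility of the holonomy of compact affine manifolds with parallel volume.

\begin{lemma}\label{volume}
Suppose that $J'$ is closed. No finite index subgroup of $\Gamma$ preserves a hypersurface $\Sigma\subset G/J'$ whose inclusion is a homotopy equivalence.
\end{lemma}

\begin{proof}
After passing to a finite cover of $Q$, suppose that $\Gamma$ preserves $\Sigma$. Consider the bundles over $Q$
\[
B_0=\Gamma\backslash(\wt Q\times\Sigma)\ \subset\ B=\Gamma\backslash(\wt Q\times G/J').
\]
By the homotopy exact sequences, this inclusion is a weak homotopy equivalence. The volume form of $G/J'$ defines a closed form on $B$. Its restriction to $B_0$ vanishes, because its degree exceeds $\dim\Sigma$. So it is exact. But its pullback by the section of $B$ defined by $\dev$ is a volume form on the compact manifold $Q$, a contradiction.
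\end{proof}

\section{Completeness: the case of unipotent isotropy}\label{unip}

Here $I=K\ltimes U$ and $J=U$, a vector group. The lightlike vector fixed by $I$ defines a vector field $V$ on $M$ that commutes with the local Killing fields. At any point, a nonzero nilpotent element of the isotropy algebra is a multiple of an endomorphism
\begin{equation}\label{nilp}
E(v)=g(v,e)V-g(v,V)e,\qquad e\in V^\perp,\quad g(e,e)=1.
\end{equation}

That noncompact isotropy produces totally geodesic lightlike hypersurfaces is an observation of Gromov \cite{Gr}, used in \cite{DZ,Ze}. We need the following precise form of it.

\begin{lemma}\label{kundt}
The form $B(a,b)=g(\nabla_aV,b)$ vanishes on $V^\perp\times V^\perp$. Consequently $V^\perp$ is tangent to a totally geodesic foliation $\mathcal F$, and the flow of $V$ preserves the degenerate metric of each leaf.
\end{lemma}

\begin{proof}
Fix $x$ and a Killing field vanishing at $x$ whose linear part is of the form \eqref{nilp}. This field is linear in normal coordinates. Its zero set near $x$ is the totally geodesic submanifold $\Sigma=\exp_x(\ker E)$. At each $y\in\Sigma$ its linear part is nilpotent, with kernel $T_y\Sigma$. By \eqref{nilp} applied at $y$, the field $V$ is orthogonal to $\Sigma$ everywhere. For fields $a,b$ tangent to $\Sigma$ we get $B(a,b)=-g(V,\nabla_ab)=0$. So $B_x$ vanishes on $\ker E\times\ker E$.

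Now $V^\perp_x=\ker E\oplus\RR e$. We have $Ee=V$, and $e=Ef$ for some vector $f$. Since $B_x$ is $E$-invariant, for $z\in\ker E$ we obtain
\[
B(e,z)=-B(f,Ez)=0,\qquad B(z,e)=-B(Ez,f)=0,\qquad B(e,e)=-B(f,V).
\]
The last term vanishes because $g(V,V)=0$. This proves the first assertion. The others follow from the identities $g(\nabla_ab,V)=-B(a,b)$ and $(\mathcal L_Vg)(a,b)=B(a,b)+B(b,a)$, for sections $a,b$ of $V^\perp$.
\end{proof}

The constant fields that project into $V^\perp$ thus form a subalgebra $\mf h\supset\mf i$ of codimension one in $\mf g$. It corresponds to the Killing fields tangent to the local leaf $F$ through $x_0$.

\begin{proposition}
The fields of $\mf h$ are complete.
\end{proposition}

\begin{proof}
By Lemma \ref{kundt}, the local quotient $F/V$ is a Riemannian manifold. Killing fields tangent to $F$ project to Killing fields of $F/V$. Let $\mf a$ be the kernel of this projection, regarded as an ideal of $\mf h$. By \eqref{nilp}, an element of $\mf u$ projects to a Killing field whose $1$-jet vanishes at a point. So $\mf u\subset\mf a$.

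Along $F$, an element of $\mf a$ has the form $\varphi V$, and $V\varphi=0$ since it commutes with $V$. Hence the bracket of two elements of $\mf a$ vanishes on $F$. A Killing field vanishing on a hypersurface is zero, because its linear part is skew-symmetric of rank at most one. Therefore $\mf a$ is abelian, and
\begin{equation}\label{affine}
\operatorname{Ad}(\exp w)\xi=\xi+[w,\xi]\qquad(w\in\mf u,\ \xi\in\mf h).
\end{equation}

Trivialize the $U$-bundle $P\to Q$ as $Q\times\mf u$. By \eqref{affine}, the value of $\xi\in\mf h$ at $(q,w)$ is the translate of the value of $\xi+[w,\xi]$ at $(q,0)$. Its $\mf u$-component is thus an affine function of $w$, with coefficients bounded on the compact manifold $Q$. Along a trajectory we have $|\dot w|\leq m(1+|w|)$ for some constant $m$. So the trajectory stays in a compact set during any bounded time interval.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} and of Theorem \ref{main} (iii) in case (a)]
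Let $H\subset G$ be the connected subgroup with Lie algebra $\mf h$. It is closed. Otherwise it would be dense, hence normal, whereas connected normal Lie subgroups of a simply connected group are closed. So $G/H$ is a simply connected $1$-manifold, which we identify with $\RR$. The bundle $\pi:G\to\RR$ has a section, with image $T$ say, and $H$ is simply connected.

By the preceding proposition, $H$ acts on $\wt P$ on the right, and $\delta$ is equivariant. Therefore the action map $\delta^{-1}(T)\times H\to\wt P$ is a diffeomorphism. In particular $\delta^{-1}(T)$ is a connected $1$-manifold, so the local diffeomorphism $\delta^{-1}(T)\to T\simeq\RR$ is injective. Hence $\delta$ is a diffeomorphism onto $\pi^{-1}(\Theta)$, for some open interval $\Theta$.

The fibres of $\wt P\to\wt Q$ are mapped onto cosets of $J'$. So $J'$ is locally closed, hence closed. The holonomy preserves $\Theta$. It also preserves the orientation of $\RR$, since $G$ is connected. If $\Theta$ had a finite endpoint, $\Gamma$ would preserve the fibre of the bundle $G/J'\to\RR$ over that endpoint. Lemma \ref{volume} forbids this. So $\Theta=\RR$, and $\delta$ is a diffeomorphism onto $G$.

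Finally, $\mathcal F$ lifts to the fibration $\wt M=G/I'\to G/H$.
\end{proof}

\section{Completeness: the case of isotropy $SO_0(1,1)\times K$}\label{boost}

Let $A$ generate $J=SO_0(1,1)$, with nonzero eigenvalues $\pm1$ on $\RR^{1,n-1}$. By \eqref{module}, $\ad A$ is diagonalizable on $\mf g$. Since $A$ is central in $\mf i$, we have
\[
\mf g=\RR X\oplus\mf g_0\oplus\RR Y,\qquad [A,X]=X,\quad[A,Y]=-Y,
\]
where $\mf g_0\supset\mf i$ is the centralizer of $A$. Put $Z=[X,Y]\in\mf g_0$. There are linear forms $\alpha,\beta$ on $\mf g_0$ such that, for $W\in\mf g_0$,
\[
[W,X]=\alpha(W)X,\qquad[W,Y]=\beta(W)Y,\qquad[W,Z]=(\alpha+\beta)(W)Z.
\]
Taking $W=Z$ gives $\beta(Z)=-\alpha(Z)$. After rescaling $Y$, we may assume that
\[
[Z,X]=2\epsilon X,\qquad[Z,Y]=-2\epsilon Y,\qquad\epsilon\in\{0,1\}.
\]
The span $\mf s$ of $X,Y,Z$ is an ideal of $\mf g$. It is $\RR^2$ or the Heisenberg algebra if $\epsilon=0$, and $\mf{sl}(2,\RR)$ if $\epsilon=1$.

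Whenever $\lambda=1-\epsilon bt$ is positive, the following identity holds in $G$:
\begin{equation}\label{commute}
e^{bY}e^{(t/\lambda)X}=e^{tX}e^{(b/\lambda)Y}e^{cZ},\qquad
c=\begin{cases}-bt&\text{if }\epsilon=0,\\ \log\lambda&\text{if }\epsilon=1.\end{cases}
\end{equation}
For $\epsilon=0$ this is the Heisenberg relation. For $\epsilon=1$ it is checked on $2\times2$ matrices, and it lifts to $\wt{SL}(2,\RR)$ because the region $bt<1$ is connected.

\subsection{The lifetime of $X$}
We write $pe^{t\xi}$ for the flow of $\xi\in\mf g$ on $P$, where it is defined. The fields of $\mf g_0$ are $J$-invariant, hence complete. Let $\tau(p)\in(0,\infty]$ be the forward lifetime of the $X$-trajectory of $p$. Put $\sigma=1/\tau$ and $\Omega=\{\tau<\infty\}$.

The $\RR$-bundle $P\to Q$ is trivial, so there is a smooth function $u>0$ on $P$ with $Au=-u$. The function $\log u$ is proper. The functions $Xu$, $Y(1/u)$ and $Z(\log u)$ are $J$-invariant, so their absolute values are bounded by some $m\geq1$.

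If $p\in\Omega$, then $u(pe^{tX})$ is an $m$-Lipschitz function of $t$, and the trajectory leaves every compact set. So this function tends to $0$ as $t\to\tau(p)$, and
\begin{equation}\label{utau}
u\leq m\tau\quad\text{on }\Omega.
\end{equation}

\begin{lemma}\label{life}
Let $p\in\Omega$. If $pe^{bY}$ is defined and $\sigma(p)-\epsilon b>0$, then
\[
\sigma(pe^{bY})=\sigma(p)-\epsilon b.
\]
The set $\Omega$ is open and $\tau$ is smooth on it, with $X\tau=-1$, $Y\sigma=-\epsilon$ and $A\tau=-\tau$.
\end{lemma}

\begin{proof}
Write $\tau=\tau(p)$, and suppose first that $|b|\leq1/(4m^2\tau)$. For $0\leq t<\tau$, put $p_t=pe^{tX}$ and let $\lambda,c$ be as in \eqref{commute}. Then $|bt|\leq1/4$, $|c|\leq1$ and $|b/\lambda|\leq1/(2m^2\tau)$.

Follow $Y$ from $p_t$ for time $b/\lambda$. By \eqref{utau}, the function $1/u$ varies along the way by at most
\[
\frac1{2m\tau}\leq\frac1{2u(p_t)}.
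\]
So this trajectory stays in a compact set and is defined for the required time, and $u\leq2u(p_t)$ on it. Consequently the curve
\[
q(t)=p_t\,e^{(b/\lambda)Y}e^{cZ},\qquad 0\leq t<\tau,
\]
is defined and smooth, and $u(q(t))\leq2e^mu(p_t)\to0$ as $t\to\tau$.

Lift this curve to $\wt P$ and apply $\delta$. Identity \eqref{commute} shows that $q$ is the $X$-trajectory of $q(0)=pe^{bY}$, with time parameter $t/\lambda$. It cannot be continued, since $u\to0$. Therefore $\tau(pe^{bY})=\tau/(1-\epsilon b\tau)$, which is the asserted formula.

For general $b$, the affine function $\sigma(p)-\epsilon b'$ has a positive lower bound for $b'$ between $0$ and $b$. So the formula follows in finitely many steps of equal length.

The flow of $W\in\mf g_0$ is globally defined and multiplies $X$ by a constant. This gives $\tau(pe^W)=e^{-\alpha(W)}\tau(p)$. Also $\tau(pe^{tX})=\tau(p)-t$. In the chart $(b,t,W)\mapsto pe^{bY}e^{tX}e^W$ around $p$, the lifetime is therefore
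\[
e^{-\alpha(W)}\Big(\frac{\tau(p)}{1-\epsilon b\tau(p)}-t\Big).
\]
The remaining assertions follow.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key} in case (b)]
Suppose that $\Omega\neq\emptyset$. Let $\mu$ be a volume form on $P$ that is constant on $\mf g$. The operators $\ad A$, $\ad X$ and $\ad Y$ have trace zero, so $A$, $X$ and $Y$ preserve $\mu$. Hence $\iota_A\mu$ descends to a volume form on $Q$, and a $J$-invariant field has the same divergence as its projection to $Q$.

Let $\epsilon=0$. By Lemma \ref{life}, $\Omega$ is invariant under the local flows of $X$, $Y$ and $\mf g_0$, in both time directions. These fields span $TP$ and $P$ is connected, so $\Omega=P$. The field $\tau X$ is $J$-invariant and has divergence $X\tau=-1$. No such field exists on the compact manifold $Q$.

Let $\epsilon=1$. The field $\sigma Y$ on $\Omega$ is $J$-invariant and has divergence $Y\sigma=-1$. We claim that it is complete on $\Omega$. Write it as $(\sigma u)\,(Y/u)$. The field $Y/u$ is $J$-invariant, hence complete on $P$, and $0<\sigma u\leq m$ by \eqref{utau}. So if the trajectory of $\sigma Y$ from $p$ is defined up to a finite time $r_0$, of either sign, it converges to a point of the form $pe^{bY}$. At time $r$ on this trajectory we have $\sigma=e^{-r}\sigma(p)$. Hence $\sigma(p)-b=e^{-r_0}\sigma(p)>0$, and the limit lies in $\Omega$ by Lemma \ref{life}. This proves the claim.

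We obtain a flow of diffeomorphisms of the open set $\Omega/J\subset Q$ that multiplies volume by $e^{-r}$. This is impossible, since the volume of $\Omega/J$ is finite and positive.

So $X$ is forward complete. Replacing $(X,Y)$ by $(-X,-Y)$ shows that it is complete. Replacing $(A,X,Y,Z)$ by $(-A,Y,X,-Z)$ shows that $Y$ is complete. Palais' theorem finishes the proof.
\end{proof}

\subsection{The foliation defined by $\mf s$}

\begin{proof}[Proof of Theorem \ref{main} (iii) in case (b)]
The subalgebra $\mf s+\mf i$ defines a foliation of $M$ preserved by local Killing fields. Its leaves are Lorentzian, since $X$ and $Y$ project to independent lightlike vectors. The metric on the normal bundle is thus positive definite. It is holonomy invariant, because $\mf s$ acts trivially on $\mf g/\mf s$.

If $Z=0$, the leaves are surfaces with a transitive abelian algebra of Killing fields, so they are flat. If $Z\notin\mf i$, then $\mf s\cap\mf i=0$. The leaves are then locally isometric to a group with Lie algebra $\mf s$, endowed with a left invariant metric that is preserved by $\ad A$ and for which $Z$ is spacelike. For $\epsilon=0$ this is Lorentz-Heisenberg geometry. For $\epsilon=1$ we have $\ad Z=2\ad A$ on $\mf s$, which gives the last case of the statement.

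It remains to exclude $0\neq Z\in\mf i$. We use the argument of Benoist and Labourie \cite{BL}, as is done in \cite{DZ} for $n=3$. Since $[Z,\mf g_0]\subset\RR Z\subset\mf i$, the element $Z$ acts trivially on $\mf g_0/\mf i$. So it is a multiple of $A$, whence $\epsilon=1$ and $Z=2A$. Then $\mf g=\mf s\oplus\mf c$, where $\mf c$ is the centralizer of $\mf s$.

Let $X^*,Y^*,Z^*$ be the $1$-forms on $P$ that are dual to $X,Y,Z$ and vanish on $\mf c$. Let $\nu$ be the closed form on $P$ given by a volume element of $\mf g/\mf s$. The form $(Z^*+\frac12d\log u)\wedge\nu$ descends to $Q$. Its differential $-X^*\wedge Y^*\wedge\nu$ is a volume form on $Q$, contradicting Stokes' theorem.
\end{proof}

\section{Completeness: the case of isotropy $SO_0(1,k)\times K$, $k\geq2$}\label{simple}

\subsection{Leaves of constant curvature}
Let $\LL$ be one of $\RR^{1,d-1}$, $dS^d$ and $\wt{AdS}{}^d$, with $d\geq3$. Its \emph{lightlike hyperplanes} are the degenerate affine hyperplanes in the flat case. In the other cases they are the components of the sets $\{\langle\cdot,v\rangle=0\}$, where $v$ is a lightlike vector of the space containing the quadric $dS^d$ or $AdS^d$. Each degenerate tangent hyperplane of $\LL$ is tangent to exactly one of them, and each of them separates $\LL$ into two \emph{half-spaces}. We use two elementary facts.

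\begin{itemize}
\item In $\RR^{1,d-1}$ and $\wt{AdS}{}^d$, written as $\RR^{d-1}\times\RR$, lightlike hyperplanes are graphs over $\RR^{d-1}$. For $\wt{AdS}{}^d$, use the coordinates $(y,\theta)\mapsto(y,\sqrt{1+|y|^2}\,e^{i\theta})$, in which the equation is $\cos(\theta-\theta_0)=\langle y,b\rangle/\sqrt{1+|y|^2}$ with $|b|=1$. So these hyperplanes are contractible, and there are no three pairwise disjoint half-spaces.

\item In $dS^d$, a lightlike hyperplane meets the equator $S^{d-1}$ transversally in a great sphere $S^{d-2}$, onto which it deformation retracts. So any two lightlike hyperplanes meet.
\end{itemize}

The next statement is a foliated form of the main step in \cite{Ca,Kl}. Its proof rests on Carri\`ere's idea that a Lorentz transformation shrinks a ball in at most one direction.

\begin{proposition}\label{leaves}
Let $Q$ be a compact manifold with a foliation and a smooth Lorentz metric along the leaves. Let $\Lambda$ be the universal cover of a leaf and $D:\Lambda\to\LL$ a local isometry. Then $D$ is injective, and the complement of its image is a union of pairwise disjoint closed half-spaces.
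\end{proposition}

\begin{proof}
A unit timelike vector $T$, given up to sign, defines a Euclidean norm by $|v|^2=g(v,v)+2g(v,T)^2$. Choose a smooth field of such norms along the foliation of $Q$, and another on $\LL$. Pull them back to norms $|\cdot|_0$ and $|\cdot|_1$ on $\Lambda$. At each point $x$ they differ by a boost. So there is a degenerate hyperplane $\Pi_x\subset T_x\Lambda$ on which $|\cdot|_0\leq|\cdot|_1$. Let $a(x)$ be the maximum of $|v|_0/|v|_1$ on $T_x\Lambda\setminus\{0\}$; this is a continuous function.

Since $Q$ is compact, there is $r>0$ such that all geodesics of $\Lambda$ with initial velocity $|v|_0\leq r$ are defined on $[0,1]$, and parallel transport along them distorts $|\cdot|_0$ by a uniformly bounded factor.

The space $\LL$ has projective charts, in which geodesics are straight lines. By a \emph{ball} we mean an open Euclidean ball $O$ that is relatively compact in such a chart. A lightlike hyperplane meets $O$ in a single hyperplane section, if at all. Parallel transport along segments of $O$ is uniformly bounded. In particular a segment of $O$, parametrized as a geodesic on $[0,1]$, has initial velocity bounded by a constant times its length. So there are $\varepsilon,m>0$, depending only on $O$, such that for all $x\in D^{-1}(O)$:

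\begin{itemize}
\item[(1)] every segment of $O$ starting at $D(x)$, of length less than $\varepsilon/a(x)$, lifts from $x$;
\item[(2)] every segment of $O$ starting at $D(x)$, tangent to $D_*\Pi_x$ and of length less than $\varepsilon$, lifts from $x$, and the endpoint $x'$ of the lift satisfies $a(x)\leq m\,a(x')$.
\end{itemize}

\emph{Step 1. Each component of $D^{-1}(O)$ is mapped injectively onto a convex set.}
Fix $x\in D^{-1}(O)$ and take $D(x)$ as the origin. Let $W$ be the set of $y\in O$ such that $[0,y]$ lifts from $x$. It is open and star-shaped, and the endpoints of the lifts define a continuous section $s:W\to\Lambda$ of $D$.

Suppose that $y,z\in W$ and $[y,z]\not\subset W$. Then $y$ and $z$ are linearly independent. Push them slightly away from $0$ within $W$, and let $\Delta$ be the closed triangle with vertices $0,y,z$. The compact set $B=\Delta\setminus W$ now contains an interior point of $\Delta$, and it avoids the two sides through $0$.

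Almost every linear form $\ell$ on the plane of $\Delta$ attains its minimum on $B$ at a single point $w$. Indeed this holds wherever the concave function $\ell\mapsto\min_B\ell$ is differentiable. Choose such a form close to the one equal to $1$ on $[y,z]$. Then $w$ is interior to $\Delta$, and $\ell(w)>0$. For small $\eta<\varepsilon$, consider the half-disc in this plane
\[
\Delta'=\{p:\ \|p-w\|\leq2\eta,\ \ell(p)\leq\ell(w)\}.
\]
It satisfies $\Delta'\setminus\{w\}\subset W$.

Let $x_t=s(tw)$ for $t<1$ close to $1$. Since $w\notin W$, property (1) gives $a(x_t)\to\infty$ as $t\to1$. On the other hand, $D_*\Pi_{x_t}$ contains a Euclidean unit vector $v_t$ of the plane with $\ell(v_t)\leq0$. The segment $[tw,tw+\eta v_t]$ lies in $\Delta'\setminus\{w\}$, so its lift is given by $s$. It ends in the compact set $\{p\in\Delta':\|p-w\|\geq\eta/2\}$, on which $a\circ s$ is bounded. By (2), $a(x_t)$ is bounded, a contradiction.

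So $W$ is convex, for every $x$. Being joined by the lift of a segment is therefore an equivalence relation on $D^{-1}(O)$. Its classes are open, so the component of $x$ is $s(W)$.

\emph{Step 2. The boundary of $W$ in $O$.}
Let $w\in O\cap\partial W$, and apply (2) at points of $W$ tending to $w$. In the limit we find an affine hyperplane $\Pi$ through $w$, degenerate at $w$, such that $\overline W$ contains a neighbourhood of $w$ in $\Pi$. By convexity, $\Pi$ is the only supporting hyperplane of $W$ at $w$, and $W$ coincides near $w$ with one side of $\Pi$.

The same holds at every point of $\Pi\cap O\cap\partial W$. So this set is open and closed in $\Pi\cap O$, hence equal to it. Thus $O\setminus W$ is a locally finite union of pairwise disjoint caps, closed in $O$ and cut off by lightlike hyperplanes.

\emph{Step 3. Gluing.}
Let $\overline\Lambda$ be the completion of $\Lambda$ for the pullback of a complete Riemannian metric on $\LL$. The map $D$ extends to $\overline\Lambda$. By Step 1, the preimage of a ball $O$ is a disjoint union of copies of sets $\overline W\cap O$. By Step 2, $\overline\Lambda$ is a manifold with boundary, and each boundary component covers a lightlike hyperplane.

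These coverings have degree one. This is clear unless $\LL=dS^3$, since otherwise the hyperplanes are simply connected. If $\LL=dS^3$, a given boundary component meets $D^{-1}(S^2)$ in a connected curve, which covers a great circle with the same degree. The component of $D^{-1}(S^2)$ containing this curve is a complete surface of curvature $1$ with geodesic boundary. Any two of its interior points are joined by a minimizing geodesic, of length at most $\pi$. So $D$ is injective on its interior, and the degree is one.

Now glue to each boundary component of $\overline\Lambda$ the closed half-space of $\LL$ that lies on the other side of its image. We obtain a connected space $\widehat\Lambda$ with a local homeomorphism to $\LL$. Over a ball $O$, the gluing adds to each copy of $\overline W\cap O$ exactly its missing caps, and the other components are whole copies of $O$. So $\widehat\Lambda\to\LL$ is a covering. It is a homeomorphism because $\LL$ is simply connected, and the proposition follows.
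\end{proof}

\subsection{End of the proof}
Here $J=SO_0(1,k)$, and we put $d=k+1\geq3$. By complete reducibility and \eqref{module}, the $\mf j$-module $\mf g$ decomposes as
\[
\mf g=\mf j\oplus\mf e\oplus\mf c,
\]
where $\mf e\simeq\RR^{1,k}$ and $\mf c\supset\mf k$ is the centralizer of $\mf j$. The subspace $\mf s=\mf j\oplus\mf e=[\mf j,\mf g]$ is normalized by $\mf j$ and $\mf c$. Since $k\geq2$, the module $\mf e$ has no nonzero invariant alternating bilinear form, so $[\mf e,\mf e]\subset\mf s$. Therefore $\mf s$ is an ideal, and $G=S\rtimes C$ with $S$ and $C$ simply connected.

The pair $(\mf s,\mf j)$ defines a locally homogeneous Lorentz metric of dimension $d$ with isotropy $\mf{so}(1,k)$. This metric has constant curvature, and $\mf s$ is its full Killing algebra for dimension reasons. So $J'$ is closed and, after rescaling $g$, $S/J'$ is one of the spaces $\LL$.

Since $C$ centralizes $J'$, the map $(sJ',c)\mapsto scJ'$ identifies $\LL\times C$ with $G/J'$. The group $G$ preserves this product. The subgroup $S$ acts only on the first factor. An element $c\in C$ acts on $C$ by left translation, and on $\LL$ by $sJ'\mapsto csc^{-1}J'$. The latter map normalizes $S$, so it is a homothety. It is an isometry if $\LL$ is not flat.

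\begin{proof}[Proof of Proposition \ref{key} in case (c)]
The ideal $\mf s$ defines a foliation of $Q$, with a Lorentz metric along the leaves coming from $\mf s/\mf j$. The fields of $\mf c$ are $J$-invariant. So $C$ acts on $\wt Q$ on the right, and $\dev:\wt Q\to\LL\times C$ is equivariant. Put $\Lambda=\dev^{-1}(\LL\times\{1\})$. Then
\[
\wt Q=\Lambda\times C,\qquad\dev=D\times\mathrm{id}.
\]
In particular $\Lambda$ is connected and simply connected. It is the universal cover of a leaf, and $D:\Lambda\to\LL$ is a local isometry. By Proposition \ref{leaves}, $D$ is injective. Its image is $\Gamma$-invariant. Suppose that it is not all of $\LL$.

If $\LL$ is flat or anti de Sitter, the boundary of $D(\Lambda)$ consists of one or two lightlike hyperplanes. Let $\Pi$ be one of them. A subgroup of $\Gamma$ of index at most two preserves $\Pi\times C$, contradicting Lemma \ref{volume}.

If $\LL=dS^d$, then $D(\Lambda)=\{f>0\}$, where $f=\langle\cdot,v\rangle$ and $v$ is lightlike. The group $\Gamma$ multiplies $f$ by positive constants, so it preserves $\xi=\operatorname{grad}\log f$. We have $\operatorname{Hess}f=-fg$ and $g(\operatorname{grad}f,\operatorname{grad}f)=-f^2$, so $\operatorname{div}\xi=1-d$. The invariant volume form of $\LL\times C$ is $S$-invariant, so it is the product of that of $\LL$ with a volume form on $C$. Thus $(\xi,0)$ descends to a field of constant nonzero divergence on $Q$, which is impossible.

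So $\dev$ is a diffeomorphism. The map $\delta$ lies over it and is equivariant under the universal cover of $J$, which acts transitively and locally freely on the fibres of $\wt P\to\wt Q$ and of $G\to G/J'$. In local trivializations, $\delta$ is therefore the product of the identity with a covering of structure groups. Hence $\delta$ is a covering.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (iii) in case (c)]
We now have $\wt M=G/I'=\LL\times N$, with $N=C/(C\cap I')$. At the base point, the tangent spaces of the factors are the two isotypic components of the representation of $J$. So the factors are orthogonal, and $N$ is spacelike. By $S$-invariance the metric is $w\,g_\LL+g_N$, with $w$ a positive function on $N$. The group $C$ acts transitively and isometrically on $N$, and multiplies $w$ by constants. These constants equal $1$ unless $\LL$ is flat.

We exclude $\LL=dS^d$ by the argument of Calabi and Markus \cite{CM}. Every isometric image of the equator meets the equator. Since $\pi_1(M)$ acts properly on $\LL\times N$, it must then act properly on $N$. By cocompactness, a fibre $\LL\times\{y\}$ is covered by finitely many translates of a compact set. This is absurd.

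Finally let $\LL$ be flat. If $w$ is constant, $\wt M$ is a product of geodesically complete manifolds. Otherwise $\operatorname{grad}\log w$ has constant norm $\kappa>0$, so its trajectories are geodesics of $N$. The product of one of them with a timelike line of $\LL$ is a totally geodesic surface, with metric $dl^2-e^{\kappa l}dt^2$. It contains lightlike geodesics with $\dot l=-e^{-\kappa l/2}$, and these are incomplete.
\end{proof}

\end{document}
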